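\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Dehn surgery and closed surfaces of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a non-trivial surgery on a knot in $S^3$ gives a manifold with an essential surface or a Heegaard surface of genus $g$, then the exterior of the knot has a closed essential surface or a Heegaard surface of genus at most $20g+10^5$. For small knots, this proves a conjecture of Baker, Gordon and Luecke on tunnel number and answers a question of Motegi on toroidal surgeries.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ with exterior $E(K)$, and let $K(r)$ be the result of $r$-Dehn surgery on $K$. A closed orientable surface in a 3-manifold is essential if it is a reducing sphere, or if it has positive genus, is incompressible and is not boundary parallel. The knot $K$ is small if $E(K)$ contains no closed essential surface. The tunnel number $t(K)$ is the Heegaard genus of $E(K)$ minus one.

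Scharlemann and Thompson \cite{ST} proved that a crossing change which unknots a satellite knot can be taken to miss the satellite torus. Armas-Sanabria and Eudave-Mu\~noz \cite{AE} showed that this fails for band moves. In the double branched cover, their bands become hyperbolic knots having an integral surgery with an essential torus that cannot be moved off the surgery solid torus. Heegaard surfaces are no easier to control: Baker, Gordon and Luecke \cite{BGL2} found integral surgeries giving a fixed manifold of genus two in which the dual knots have arbitrarily large bridge number. One can still hope that something is left in the knot exterior.

\textit{Question:} if $K(r)$, $r\neq\infty$, has an essential surface or a Heegaard surface of genus $g$, does $E(K)$ have a closed essential surface or a Heegaard surface whose genus is bounded in terms of $g$ alone?

Two open problems lie behind this question. Baker, Gordon and Luecke conjectured that $t(K)$ is bounded by a function of the Heegaard genus of any non-trivial surgery on $K$ \cite[Conjecture 1.11]{BGL1}. Motegi asked whether there is a universal bound for the number of JSJ pieces of a manifold obtained by surgery on a hyperbolic knot, see \cite{ARR,ET}.

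For the first problem, bounds are known when $r$ is far from the meridian \cite{R}, and more generally for non-integral surgeries on hyperbolic knots \cite{BGL1}. They are also known for knots of bridge distance at least three \cite{BCJTT}. These proofs bound a bridge number, which by \cite{BGL2} cannot be done for integral surgeries in general. For the second problem, there are examples with five disjoint non-parallel tori \cite{ET}, and there are bounds for tori which meet the surgery solid torus once or twice, see \cite{ARR}.

We answer the Question positively, for all knots and all slopes $r\neq\infty$, with the bound $20g+10^5$ (Theorem \ref{main}). So the conjecture of Baker, Gordon and Luecke holds for small knots, with a linear function. Also, a small knot with any non-hyperbolic surgery has tunnel number less than $100040$, and Motegi's question has a positive answer for small knots. We do not settle either problem for knots whose exterior contains a closed essential surface of low genus.

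The proof compares two surfaces $P_1$ and $P_2$ in $E(K)$, of slopes $\infty$ and $r$, and never bounds their numbers of boundary components. We enlarge a collar of $\partial E(K)$ by attaching long strips of parallel arcs of $P_1\cap P_2$. Each strip raises the genus by at most one and swallows a definite fraction of what is left of $P_2$. Alone, this would give a genus that grows with the logarithm of $|\partial P_2|$. The new step brings the genus back below a constant, while giving back only a bounded multiple of what is left of $P_2$. It rests on Proposition \ref{key}: two disks, one in each surgered manifold, whose boundaries meet in $k$ points, carry homology of rank at most $2k+1$, no matter how often they cross the knot.

That proposition is deduced from theorems of Gabai \cite{G2} and Scharlemann \cite{S1}. The annuli formed by arcs parallel in both surfaces go back to Gordon and Litherland \cite{GL}, and the use of long strips is in the spirit of \cite{AHT}. Lemmas \ref{sweep}--\ref{position} adapt known arguments on strongly irreducible surfaces \cite{BDS,Li,RS,S2,TT}.

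\section{Surfaces and bodies}\label{sec2}

Put $X=E(K)$, $T=\partial X$, $r_1=\infty$, $r_2=r\neq\infty$ and $n=20g+10^5$. Suppose that $K(r)$ has an essential surface or a Heegaard surface of genus $g$. Until Theorem \ref{main} is proved, we assume that
\[
\text{$X$ has no closed essential surface and no Heegaard surface of genus $\leq n$.}\tag{$*$}
\]
Then $K$ is not a trivial, torus or satellite knot, so it is hyperbolic. Surfaces are orientable, except for M\"obius bands, and are taken in general position. The groups $H_1$ have rational coefficients. As usual, $\chi_-(F)$ is the sum of $-\chi$ over the components of $F$ with $\chi<0$.

By a bridge surface of slope $r_i$ we mean the intersection with $X$ of a Heegaard surface of $K(r_i)$ for which the core of the attached solid torus is in bridge position. It cuts $X$ into two handlebodies, its $+$ and $-$ sides. It is strongly irreducible if it has compressing disks on both sides and any two on opposite sides meet.

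\begin{lemma}\label{exist}
For $i=1,2$ there is a connected surface $P_i$ properly embedded in $X$, with non-empty boundary of slope $r_i$, genus at most $g$ and $\chi(P_i)<0$, which is either essential or a strongly irreducible bridge surface.
\end{lemma}

\begin{proof}
If $K(r_i)$ has an essential surface of genus at most $g$, take one meeting the attached solid torus minimally. By $(*)$ it does meet it, and its intersection with $X$ is essential.

Otherwise take a bridge surface of least genus, and among these one of least bridge number. It is neither stabilized nor perturbed. It is not removable, for then $X$ would have a Heegaard surface of genus at most $g$. Taylor and Tomova \cite[Corollary 9.4]{TT} proved that such a surface can be thinned to a multiple bridge surface whose thin surfaces are essential in $X$, whose thick surfaces are strongly irreducible, and all of whose surfaces have genus at most $g$; see \cite[Section 3]{BCJTT} for this formulation. Take a thin surface if there is one, and the only thick surface otherwise. It has boundary by $(*)$, and $\chi<0$ because $K$ is hyperbolic.
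\end{proof}

\begin{lemma}\label{parity}
One can assign to each closed connected surface $S\subset\operatorname{int}X$ of genus at most $n$ an isotopy invariant $\epsilon(S)\in\mathbb Z/2$, which is $0$ for spheres and $1$ for boundary parallel tori, so that the sum of $\epsilon$ over components is unchanged by surgery along a disk.
\end{lemma}

\begin{proof}
We use induction on the genus. Note that, as far as $\epsilon$ is defined, it vanishes on surfaces lying in a ball or a handlebody. Surgery along a disk with inessential boundary then causes no change, for it splits off a sphere, and either it preserves the isotopy class of the rest or the whole surface lies in a ball.

Let $S$ have positive genus. If it is incompressible, it is a boundary parallel torus by $(*)$. Otherwise each compressing disk $\Delta$ gives a value $\epsilon(S_\Delta)$, where $S_\Delta$ is the compressed surface, and we must show that these values agree. Disjoint disks give the same value, as is seen by doing both surgeries. Any two disks on the same side are joined by a sequence of successively disjoint disks.

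So, if the values do not agree, one side gives $0$, the other gives $1$, and disks on opposite sides always meet. In particular $S$ does not lie in a ball. Compress $S$ maximally to each side, obtaining compression bodies $C_+$ and $C_-$. The boundary of $C_+\cup C_-$ is incompressible to the outside by maximality, and to the inside by \cite{CG}. By $(*)$ it consists of boundary parallel tori, hence of one or two of them. Their number is odd, so $C_+\cup C_-$ is $X$ minus a collar. Then $S$ is a Heegaard surface of $X$, contrary to $(*)$.
\end{proof}

A \emph{body} is a compact connected 3-manifold $H\subset X$ which contains a collar of $T$. Its interior is taken relative to $X$. Put
\[
\Sigma_H=\partial H-T,\qquad Z_H=\overline{X-H},\qquad c(H)=\tfrac12\chi_-(\Sigma_H).
\]
Note that $Z_H$ is irreducible. Attaching a 1-handle to $H$ raises $c$ by at most one, and attaching a 2-handle does not raise it.

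A \emph{trivial region} is a compact submanifold $Y\subset\operatorname{int}X$ bounded by a sphere or by a torus compressible in $X$. It is a solid torus or it lies in a ball, and $H_1(\partial Y)\to H_1(Y)$ is onto. A body is \emph{filled} if it contains every trivial region whose boundary it contains. Any body can be filled by adding such regions repeatedly. This adds some components of $Z_H$, does not raise $c$, and induces a surjection on $H_1(\,\cdot\,,T)$. If $H$ is filled, then $\Sigma_H$ has no spheres and at most one torus. As $H\subset S^3$, its first Betti number is the total genus of $\partial H$. Hence
\begin{equation}\label{betti}
c(H)\leq\dim H_1(H,T)\leq 2c(H)+1\qquad\text{if $H$ is filled.}
\end{equation}
We say that $H$ is \emph{light} if $c(H)<n$ and $\epsilon(\Sigma_H)=1$. A collar of $T$ is light, and $X$ is not.

\begin{lemma}\label{light}
Among bodies with $c<n$ the following hold.
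\begin{enumerate}
\item Lightness is preserved by attaching a handle and by filling.
\item A body contained in a light body is light.
\item A body containing $P_1$ or $P_2$ in its interior is not light.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{parity}, as $\epsilon$ vanishes on surfaces in a trivial region.

For (2), let $H\subset\operatorname{int}H'$. Compress $\Sigma_H\cup\Sigma_{H'}$ along disks whose interiors miss both surfaces, and delete innermost spheres, until only boundary parallel tori remain. The two regions, which may become disconnected, stay nested. At the end, a region has $\epsilon=1$ exactly when it lies in a collar of $T$. If the larger one does, so does the smaller one.

For (3), if $P_i$ is a bridge surface then $\Sigma_H$ lies in two handlebodies. If $P_i$ is essential, then $\Sigma_H$ can be completely compressed in the complement of $P_i$, and no boundary parallel torus misses $P_i$.
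\end{proof}

Given a body $H$, write $\Sigma=\Sigma_H$, $Z=Z_H$ and $A_i=P_i\cap Z$. Let $x_i=x_i(H)=\chi_-(A_i)$, and let $a_i$ be the number of annuli among the components of $A_i$. The \emph{complexity} of $A_i$ is $(x_i,a_i)$, ordered lexicographically. Cutting along an essential arc lowers it.

We say that $P_i$ is \emph{well placed} for $H$ if each component of $P_i\cap H$ meets $T$, and $A_i$ is either incompressible in $Z$ or compressible to both sides. By the first condition, a compressing disk for $A_i$ is one for $P_i$. So if $A_i$ is compressible, then $P_i$ is a bridge surface, and the boundaries of all compressing disks of $A_i$ lie in a single component, which has $\chi<0$. It follows that filling $H$ keeps $P_i$ well placed.

By a \emph{disk for} $A_i$ we mean a compressing or $\partial$-compressing disk in $Z$. Its \emph{trace} is the essential circle or arc in which it meets $A_i$. We say that $A_i$ is \emph{strongly irreducible} if it is compressible to both sides and any two disks for $A_i$ on opposite sides meet. It is \emph{tight} if it has no disk components, and either it has no disks at all or it is strongly irreducible. If $A_i$ is tight then $\partial A_i$ is essential in $\Sigma$, for an innermost inessential curve would give a compressing disk with boundary parallel trace.

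\begin{lemma}\label{sweep}
Let $A=A_i$ be strongly irreducible, and let $\Delta^+,\Delta^-$ be disks for $A$ on opposite sides.
\begin{enumerate}
\item Let $G$ be a surface properly embedded in $Z$. After an isotopy of $A$ supported near $\Delta^+\cup\Delta^-$, no component of $A\cap G$ is essential in $A$ and inessential in $G$.
\item Let $\alpha$ be an essential circle or arc in $A$ which misses both traces. Then no disk $G\subset Z$ transverse to $A$ is bounded by $\alpha$, or by $\alpha$ and an arc in $\Sigma$.
\end{enumerate}
Part (2) also holds for a circle $\alpha$ and two compressing disks of a strongly irreducible bridge surface in $X$.
\end{lemma}

\begin{proof}
Take a generic isotopy $A^s$, $-1\leq s\leq1$, with $A^0=A$, which as $s\to\pm1$ pushes $A$ across $\Delta^\pm$ until what is left of this disk misses $G$. Give a transverse position the label $\pm$ if some component of $A^s\cap G$ is the trace of a disk on the $\pm$ side.

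A component which is essential in $A^s$ and inessential in $G$ produces a label. Indeed, take an innermost such component in $G$. The circles and arcs inside the disk it cuts off are inessential in $A^s$, and are removed by disk exchanges.

The curves of intersection in one position, or in two positions separated by a single tangency, can be made disjoint in $A$. So they cannot give opposite labels. The position $s=\pm1$ does not have the label $\mp$. Therefore some position has no label, which proves (1). In (2), $\alpha$ would give a label to every position. For a bridge surface the proof is the same, and only circles occur.
\end{proof}

All isotopies in the next two lemmas can be taken fixed on any given body $B\subset\operatorname{int}H$.

\begin{lemma}\label{tighten}
Suppose that $P_1$ and $P_2$ are well placed for $H$. By attaching 2-handles to $H$, filling, and isotoping each $P_i$, we can arrange that $H$ is filled, $Z$ is $\partial$-irreducible, both $P_i$ are well placed and both $A_i$ are tight. Neither complexity increases.
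\end{lemma}

\begin{proof}
Consider one surface $A=A_i$. A $\partial$-compression along $\Delta$ amounts to adding a neighborhood of $\Delta$ to $H$, which changes $H$ only by an isotopy. It attaches a band to $P_i\cap H$, lowers the complexity and creates no compressing disk. If there is a compressing disk on the side of $\Delta$, an outermost arc argument gives one that misses $\Delta$, and this one survives.

If $A$ is incompressible, $\partial$-compress it as long as possible. Suppose that $A$ is compressible but not strongly irreducible, and take disjoint disks $\Delta^+,\Delta^-$. They are not both compressing disks. If one of them is, $\partial$-compress along the other. If neither is, and $\partial$-compressing along one of them leaves $A$ compressible to both sides, do that. Otherwise each of them meets all compressing disks on the opposite side, and $\partial$-compressing along both makes $A$ incompressible. In all cases $P_i$ stays well placed. Eventually $A$ has no disks or is strongly irreducible.

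Suppose now that $\Sigma$ has a compressing disk $G\subset Z$. We can assume that all components of $A\cap G$ are inessential in $A$, using Lemma \ref{sweep}(1) in the strongly irreducible case. Surgery on $G$ along them gives a compressing disk for $\Sigma$ which misses $A$, and compressing disks for $A$ can be chosen to miss it. Attach a 2-handle along it, fill, and start again. When $Z$ is $\partial$-irreducible and $H$ is filled, the disk components of $A$ cut off balls, which we push into $H$ together with their contents.

The final body is obtained by adding to $H$ a maximal compression body of $\Sigma$ in $Z$ and filling. It is unique up to isotopy, so we can use the same body for $i=1$ and $i=2$.
\end{proof}

A component of $A_1\cap A_2$ is \emph{bad} if it is essential in exactly one of the two surfaces.

\begin{lemma}\label{position}
Suppose that $Z$ is $\partial$-irreducible and that $A_1,A_2$ are tight. They can be isotoped so that $\partial A_1$ and $\partial A_2$ meet minimally, there are at most four bad components, no arc is inessential in both surfaces, and every disk in $A_i$ bounded by a circle of $A_1\cap A_2$ contains a bad component.
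\end{lemma}

\begin{proof}
Make the boundaries meet minimally, and keep them fixed from now on. Since $\Sigma$ is incompressible in $Z$, no arc is inessential in both surfaces. If $A_i$ has no disks, a component essential in $A_i$ is essential in the other surface. So, unless both surfaces are strongly irreducible, Lemma \ref{sweep}(1), applied with compressing disks, removes all bad components.

Suppose that both are strongly irreducible. Using compressing disks, take isotopies $A_1^s$ and $A_2^u$ as in the proof of Lemma \ref{sweep}. Shrink each disk towards a point which is missed by the other surface throughout its isotopy. Generically, the non-transverse positions form a graph in the square $[-1,1]^2$, whose edges correspond to single tangencies and whose vertices are birth-death points or crossings with two tangencies \cite{RS}. Give a region the label $i^\pm$ if some component of the intersection is the trace of a disk for $A_i$ on the $\pm$ side. A region with no label has no bad components.

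Otherwise choose one label for each region. As before, regions sharing an edge do not have opposite labels, the label $1^\mp$ does not occur along $s=\pm1$, and $2^\mp$ does not occur along $u=\pm1$. Place $1^+,2^+,1^-,2^-$ in this order on a circle. The labels define a map from the square minus the vertices to the circle, of degree $\pm1$ on the boundary. Hence all four labels occur around some crossing. In a region at this crossing, at most four components pass near the two tangencies. Each of the others persists in the four regions, so it misses traces of disks on both sides of both surfaces. By Lemma \ref{sweep}(2) it is not bad.

Finally, if a disk bounded by a circle contains no bad component, then an innermost circle in it is inessential in both surfaces. It is removed by an isotopy that creates no new components.
\end{proof}

\section{Caps}\label{sec3}

Let $\widehat P_i\subset K(r_i)$ be the closed surface obtained from $P_i$ by adding meridian disks of the attached solid torus, which we call vertices. For a disk $E\subset\widehat P_i$ with $\partial E\subset\operatorname{int}P_i$, put $E^\circ=E\cap X$. We say that $E$ is a \emph{cap} if it contains a vertex, and no circle in $E^\circ$ which encloses a vertex bounds a disk in $X$ transverse to $P_i$. A subdisk of a cap is again a cap, provided that it contains a vertex. Intersections of caps are taken in $X$.

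\begin{lemma}\label{many}
If $P_i$ is well placed for $H$, then it has at least $x_i(H)-2g-6c(H)$ disjoint caps with boundary in $\Sigma$.
\end{lemma}

\begin{proof}
Let $A'$ be the union of the components of $A_i$ with $\chi<0$; we can assume that it is non-empty. By Euler characteristic, at least $x_i+2-2g$ components of $\widehat P_i-\operatorname{int}A'$ are disks. Since each component of $P_i\cap H$ meets $T$, each of these disks contains a vertex, and a circle in it which encloses a vertex is essential in $P_i$. If $P_i$ is essential, they are all caps. The same is true if $A_i$ is compressible, by Lemma \ref{sweep}(2), because there are compressing disks on both sides with boundary in $A'$.

Suppose then that $P_i$ is a bridge surface and $A_i$ is incompressible. Add to $H$ neighborhoods of the disk components of $A_i$, and then the regions cut off by boundary parallel annuli of $A_i$. This does not change $A'$ or raise $c$. Now the curves of $P_i\cap\Sigma$ are essential in both surfaces. No annulus of $\Sigma$ cut along $P_i$ is parallel to an annulus in $P_i$, since the latter would contain no component of $P_i\cap H$, and so would be a boundary parallel component of $A_i$.

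Let $\mathcal A$ be the union of the annuli of $\Sigma$ cut along $P_i$ which lie on the $+$ side. We claim that some compressing disk $\Delta^+$ for $P_i$ on that side has boundary disjoint from $\mathcal A$. This is clear if one of the annuli is compressible on that side. Otherwise take a compressing disk which meets $\mathcal A$ only in spanning arcs. If there are any, an outermost one gives a $\partial$-compression of one of the annuli. The result is a disk missing $\mathcal A$, and it is essential because the annulus is not parallel into $P_i$. Find $\Delta^-$ in the same way.

The pieces of $\Sigma$ which are not annuli have at most $3\chi_-(\Sigma)=6c$ boundary curves. So the connected set $\partial\Delta^+\cup\partial\Delta^-$ meets at most $6c$ curves of $P_i\cap\Sigma$, and at most $6c+1$ of our disks. The others are caps by Lemma \ref{sweep}(2).
\end{proof}

The fact that $r_1\neq r_2$ is used only in the next two statements. The first needs a theorem of Scharlemann \cite{S1}: if $k$ is a knot in a compact orientable 3-manifold with compressible boundary, its exterior is irreducible and $\partial$-irreducible, and some non-trivial surgery on $k$ is reducible, then $k$ is cabled.

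\begin{lemma}\label{meet}
If $E$ is a cap of $P_1$ and $D$ is a cap of $P_2$, then $\partial E$ meets $D$ or $\partial D$ meets $E$. In particular, if $P_2$ is well placed for a body $V$ and $E^\circ\subset\operatorname{int}V$, then
\[
x_2(V)\leq|\partial E\cap P_2|+2g+6c(V).
\]
\end{lemma}

\begin{proof}
The boundary of a cap does not lie in a ball of $X$, since the cap would meet the boundary of that ball in a circle enclosing a vertex. Suppose that $\partial E$ misses $D$ and $\partial D$ misses $E$, and let $W$ be the exterior of $\partial E\cup\partial D$ in $X$. Then $W$ is irreducible and has three boundary tori, so it is $\partial$-irreducible. The disk $E$ compresses a boundary torus of the filling $W(r_1)$. The disk $D$ compresses a boundary torus of $W(r_2)$, which is therefore reducible, as it has two boundary components. By Scharlemann's theorem $K$ is cabled. This is not possible, because $K$ is hyperbolic.

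For the inequality, the caps given by Lemma \ref{many} for $P_2$ and $V$ have boundary disjoint from $E$. So each of them contains a point of $\partial E$.
\end{proof}

We now need two theorems of Gabai. The Thurston norm is the same for singular and for embedded surfaces \cite[Corollary 6.18]{G1}. The second is a special case of \cite[Corollary 2.4]{G2}. Let $M$ be a Haken manifold whose boundary consists of tori, let $T$ be one of them, and let $S$ be a norm minimizing surface for a class in $H_2(M,\partial M)$ which misses $T$. If every torus that cobounds a submanifold of $M$ with $T$ is parallel to $T$, then $S$ stays incompressible in all Dehn fillings of $T$ but at most one.

\begin{proposition}\label{key}
Let $E$ and $D$ be caps of $P_1$ and $P_2$ such that $\partial E\cap D=E\cap\partial D$, and let $k$ be the number of points in this set. Let $V\neq X$ be a filled body which contains $E^\circ\cup D^\circ$ in its interior. Then the images of $H_1(E^\circ,E^\circ\cap T)$ and $H_1(D^\circ,D^\circ\cap T)$ in $H_1(V,T)$ span a subspace of dimension at most $2k+1$.
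\end{proposition}

\begin{proof}
By Lemma \ref{meet}, $k\geq1$. So $\Theta=\partial E\cup\partial D$ is a connected graph with $\chi(\Theta)=-k$. Let $W=V-\operatorname{int}N(\Theta)$. It is irreducible, since $V$ is filled and $\Theta$ does not lie in a ball. Among the closed oriented surfaces in $\operatorname{int}W$ which are homologous to $\partial N(\Theta)$ modulo multiples of $[T]$, choose one, $S$, that minimizes $\chi_-$. We can assume that $S$ is incompressible and that no union of its components is trivial modulo $[T]$. Then $\chi_-(S)\leq2k$. Also $S$ separates $\Theta$ from $\Sigma_V$, for every arc from $\partial N(\Theta)$ to $\Sigma_V$ has intersection number $\pm1$ with it.

We first show that $S$ is incompressible in $W(r_1)$ or in $W(r_2)$. Cut $W$ along compressing disks for $\partial W$ which miss $S$, until all pieces are $\partial$-irreducible. Let $Y$ be the piece that contains $T$. It is enough to show that $S_0=S\cap Y$ is incompressible in $Y(r_1)$ or in $Y(r_2)$, and we can assume that $S_0\neq\emptyset$. By Myers \cite{M}, we can remove a knot from a second copy of $Y$ to obtain a manifold $Y^*$ which is irreducible, $\partial$-irreducible, atoroidal and anannular. Glue $Y^*$ to $Y$ along $\partial Y-T$. The result $M$ is Haken, has three boundary tori, and $S_0$ is incompressible in it.

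A surface homologous to $S_0$ in $H_2(M,\partial M)$ can be closed up near $\partial M$ without raising $\chi_-$. Its image under the folding map $M\to Y$ is a singular surface homologous to $S_0$ modulo $[T]$. By the choice of $S$ and Gabai's first theorem, $S_0$ is norm minimizing in $M$. For the same reason no union of its components is trivial in $H_2(M,\partial M)$.

Suppose that a torus $T'$ cobounds with $T$ a submanifold $Q$ of $M$. It separates $T$ from the other two boundary tori, so it is incompressible and can be isotoped into $Y$. Then $Q\subset Y$. If $T'$ were compressible in $X$, then $\overline{X-Q}$ would be a trivial region with boundary in $V$, giving $V=X$. So $Q$ is a collar of $T$. Gabai's second theorem now applies, and the assertion follows.

The situation is symmetric in $E$ and $D$, so assume that $S$ is incompressible in $W(r_1)$. A circle of $E\cap S$ bounds a subdisk of $E$ lying in $W(r_1)$, and hence bounds a disk in $S$. As $E$ is a cap, the circle encloses no vertex. Let $U$ be the component of $V$ cut along $S$ which contains $\Theta$. It follows that $U$ contains $T$, and that every path in $E^\circ$ with ends in $T\cup\partial E$ is homotopic into $U$, fixing its ends.

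Each vertex of $D$ is joined to $\partial D$ by a path made of vertices and arcs of $E\cap D$. Otherwise the outer boundary of a neighborhood of its component would bound a cap contradicting Lemma \ref{meet}. Now $H_1(D^\circ,D^\circ\cap T)$ is generated by paths between vertices, and the class of such a path depends only on its end vertices. So it is generated by paths in $T\cup E^\circ\cup\Theta$. Therefore both images in the statement lie in the image of $H_1(U,T)$.

The surface $\partial U-T$ is a union of components of $S$. None of them is a torus compressible in $X$, for such a torus would bound a trivial region in $V$ missing $\Theta$, and would be null-homologous in $W$. At most one is a boundary parallel torus. So $\partial U-T$ has total genus at most $\chi_-(S)+1\leq2k+1$. As $U\subset S^3$, this bounds $\dim H_1(U,T)$.
\end{proof}

\section{Dehn surgery}\label{sec4}

A \emph{configuration} is a filled light body $H$ with $c(H)\leq1120$, together with positions of $P_1$ and $P_2$ which are well placed for it. It is \emph{prepared} if it satisfies the conclusions of Lemmas \ref{tighten} and \ref{position}. Any configuration can be prepared without raising $c$ or either complexity. A configuration $H$ \emph{extends} a configuration $B$ if $B\subset\operatorname{int}H$ and its surfaces are obtained from those of $B$ by isotopies fixed on $B$.

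\begin{lemma}\label{large}
In a prepared configuration, $x_i>20g+70000$ for $i=1,2$. Hence $2g+6\cdot1120\leq x_i/10$.
\end{lemma}

\begin{proof}
Suppose not. Add to $H$ neighborhoods of the components of $A_i$, one at a time. A component with $\chi=-y$ is added by attaching $y+1$ 1-handles and a 2-handle. Since $A_i$ has no disk components and $\partial A_i$ is essential in $\Sigma$, no spheres appear, and $c$ grows by $y$. So $c$ never exceeds $1120+x_i+1$, which is less than $n$. We end with a light body containing $P_i$, contrary to Lemma \ref{light}.
\end{proof}

Let $H$ be prepared. An \emph{edge} is an arc of $A_1\cap A_2$ which is essential in both surfaces. A \emph{rectangle} of $A_i$ is a disk piece of $A_i$, cut along the other surface, which is bounded by two edges and two arcs of $\partial A_i$. Two edges are in the same \emph{family} of $A_i$ if they are joined by a chain of rectangles of $A_i$. An edge is \emph{inner} if it has rectangles on both sides, in both surfaces. A \emph{strip} of $A_i$ is a chain of rectangles between two inner edges.

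A \emph{ring} is either an annulus component of some $A_i$ which is a union of rectangles, or the union of a strip of $A_1$ and a strip of $A_2$ which have the same two end edges and are otherwise disjoint. In the second case it is an annulus or a M\"obius band.

\begin{lemma}\label{attach}
Let $R$ be a strip or a ring, and let $H'=H\cup N(R)$. After at most one $\partial$-compression, each $P_i$ is well placed for $H'$. If $R$ is a strip then $c(H')\leq c(H)+1$. If $R$ is a ring then $c(H')=c(H)$, and both complexities go down.
\end{lemma}

\begin{proof}
Each component of $P_i\cap H'$ meets $T$. If $A_i$ is incompressible, it stays so. Suppose, say, that $A_1$ is strongly irreducible. The rectangles of $A_2$ on the $+$ side of $A_1$ are disjoint. We claim that some disk $\Delta^+$ for $A_1$ on that side misses all of them.

Choose $\Delta^+$ meeting them minimally. A circle of intersection, or an arc with its ends on one side or on adjacent sides of a rectangle, would allow a surgery on $\Delta^+$ along an innermost or outermost piece of the rectangle. One of the resulting disks would have essential trace and fewer intersections. So each arc joins opposite sides of a rectangle. If there is any, take an outermost subdisk $\delta$ of $\Delta^+$ whose boundary consists of such an arc and an arc in $A_1$ or in $\Sigma$. The union of $\delta$ with half of the rectangle can be pushed off all these rectangles. It meets $A_1$ in a single arc, and this arc is essential. Indeed, either it is parallel to an edge, or the rest of the boundary of the disk is parallel to a side of the rectangle in $\partial A_2$. In the latter case, an inessential arc would give a bigon between $\partial A_1$ and $\partial A_2$ in the incompressible surface $\Sigma$. This proves the claim. Choose $\Delta^-$ in the same way.

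The two traces miss every edge which has rectangles of $A_2$ on both sides. So $\Delta^\pm$ miss all strips of $A_2$ and all annuli of $A_2$ made of rectangles. The traces also miss all strips and annuli of $A_1$. A trace meeting one of these would be a spanning arc inside it, and could be made disjoint from the other trace. Hence $\Delta^\pm$ lie in $Z_{H'}$. If $P_1\cap Z_{H'}$ compresses to only one side, say the $-$ side, then $\Delta^+$ is a $\partial$-compressing disk which meets all compressing disks on the $-$ side. Pushing $P_1$ across it makes $P_1\cap Z_{H'}$ incompressible.

A strip is attached as a 1-handle. The boundary of a ring is essential in $\Sigma$: for a component of $A_i$ by tightness, for an annulus made of two strips by the absence of bigons, and for a M\"obius band because $S^3$ contains no projective plane. So attaching a ring creates no sphere and does not change $\chi(\Sigma)$. It cuts each $A_i$ along at least one edge, which lowers its complexity.
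\end{proof}

A configuration is \emph{reduced} if it is prepared and has no rings. A ring is attached as a 1-handle and a 2-handle, so lightness is preserved. By preparing and attaching rings alternately, any configuration can therefore be reduced without raising $c$ or $x_2$. If it extended $B$, it still does.

\begin{lemma}\label{count}
Let $H$ be a reduced configuration.
\begin{enumerate}
\item There is a strip of $A_1$ whose attachment lowers $x_2$ to at most $\frac{24}{25}x_2$.
\item There are caps $E$ of $P_1$ and $D$ of $P_2$ such that $E^\circ$ and $D^\circ$ are components of $P_1\cap H$ and $P_2\cap H$, with $|\partial E\cap P_2|\leq23x_2$ and $|\partial E\cap\partial D|\leq25$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $A_i$ with $\chi<0$ contain at most $3x_i$ disjoint non-parallel essential arcs. By Lemma \ref{position}, the region between two consecutive parallel edges is a rectangle or contains a bad component. No annulus is a union of rectangles. So the number $f_i$ of families of $A_i$ is at most $3x_i+4$, and each family is a linear chain.

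No two inner edges lie in the same family in both surfaces, for a closest such pair would be the ends of two strips forming a ring. So there are at most $f_1f_2$ inner edges. At most $2f_1+2f_2+4$ arcs of $A_1\cap A_2$ are not inner edges. By Lemma \ref{large}, the total number $m$ of arcs satisfies
\[
m\leq(3x_1+6)(3x_2+6)\leq10x_1x_2.
\]

By Lemmas \ref{many} and \ref{large}, $P_i$ has at least $0.9\,x_i$ disjoint caps with boundary in $\Sigma$. Pass to innermost curves of $P_i\cap\Sigma$ in them. As $A_i$ has no disk components, we get that many caps whose intersections with $X$ are components of $P_i\cap H$. Since $|\partial A_1\cap\partial A_2|=2m$, one of those of $P_1$, say $E$, has $|\partial E\cap P_2|\leq20x_2/0.9\leq23x_2$. One of those of $P_2$ then contains at most $23/0.9<26$ of these points. This proves (2).

By Lemma \ref{meet}, the boundary of each of these caps of $P_1$ meets the boundary of each of those of $P_2$. So $2m\geq0.81\,x_1x_2$, and there are at least $0.4\,x_1x_2$ inner edges. Some family of $A_1$ contains at least $x_2/8$ of them. Let $R$ be the strip between the first and the last. These inner edges lie in distinct families of $A_2$. So among them there are $p\geq x_2/8-4$ pairwise non-parallel arcs in the components of $A_2$ with $\chi<0$.

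Let $x'$ be the value of $\chi_-$ after cutting $A_2$ along these $p$ arcs. The cut surface contains $3x'$ disjoint non-parallel essential arcs, which together with the $p$ given ones are non-parallel in $A_2$. Hence $p+3x'\leq3x_2$, and $x'\leq\frac{24}{25}x_2$.
\end{proof}

The next lemma is the step which brings the genus back down.

\begin{lemma}\label{reset}
Let $H$ be a reduced configuration extending a configuration $B$ with $c(B)\leq480$. Suppose that, for each $i$, either $P_i\cap Z_B$ is incompressible in $Z_B$ or $P_i\cap Z_H$ is compressible to both sides in $Z_H$. Then there is a configuration $V$ extending $B$ with
\[
c(V)\leq2c(B)+52,\qquad x_2(V)\leq24\,x_2(H).
\]
\end{lemma}

\begin{proof}
Take $E$ and $D$ as in Lemma \ref{count}(2). We first arrange that every circle of $P_1\cap P_2$ in $E$ or in $D$ meets $B$. No such circle encloses a vertex, for a parallel circle would bound a cap contradicting Lemma \ref{meet}. Suppose that one of them, say in $D$, misses $B$. The disk it bounds in $D^\circ$ misses $B$ too, as each component of $P_2\cap B$ meets $T$. Take an innermost disk $\delta$ in it. Then $\delta$ lies in $Z_B$ and misses $Z_H$, so by hypothesis it is not a compressing disk for $P_1$. Thus $\partial\delta$ bounds a disk $\delta'\subset P_1$, which also lies in $H-B$. Exchange $\delta'$ for a copy of $\delta$ pushed off $P_2$. This is an isotopy of $P_1$ fixed on $B$ which removes the circle and changes neither the arcs of $P_1\cap P_2$ nor $A_1$.

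Now cut $E$ along the arcs of $E\cap P_2$ that miss $B$; these have both ends in $\partial E$. Let $E'$ be a piece containing a vertex, with a small neighborhood of those arcs removed. Obtain $D'$ from $D$ in the same way. Then $E'$ and $D'$ are caps, and every component of $E'\cap P_2$ or $D'\cap P_1$ meets $B$. A component of $P_1\cap B$ which meets $E'$ lies in it, and similarly for $D'$. Moreover $|\partial E'\cap P_2|\leq23x_2(H)$, and $\partial E'\cap D'=E'\cap\partial D'$ has at most $25$ points.

Let $V$ be obtained by filling a regular neighborhood of $B\cup E'^\circ\cup D'^\circ$. It lies in a slight enlargement of the filled body $H$, so $V\neq X$. Each component of $P_i\cap V$ meets $B$, and hence $T$. Since $V$ lies between $B$ and $H$, the hypothesis shows that both surfaces are well placed for $V$.

Every component of $E'^\circ\cap B$ meets $T$, and so does every component of $D'^\circ\cap(B\cup E'^\circ)$. By the Mayer--Vietoris sequence, $H_1(V,T)$ is spanned by the images of $H_1(B,T)$, $H_1(E'^\circ,E'^\circ\cap T)$ and $H_1(D'^\circ,D'^\circ\cap T)$. By \eqref{betti} and Proposition \ref{key},
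\[
c(V)\leq\dim H_1(V,T)\leq(2c(B)+1)+51.
\]
So $V$ is light, by Lemma \ref{light}(2). Finally, Lemmas \ref{meet} and \ref{large} give
\[
x_2(V)\leq23x_2(H)+2g+6c(V)\leq24x_2(H).\qedhere
\]
\end{proof}

These lemmas combine to give the main result.

\begin{theorem}\label{main}
Let $K$ be a knot in $S^3$ and let $r\neq\infty$. If $K(r)$ has an essential surface or a Heegaard surface of genus $g$, then $E(K)$ has a closed essential surface or a Heegaard surface of genus at most $20g+10^5$.
\end{theorem}

\begin{proof}
Assume $(*)$. The \emph{order} of a configuration is the number of indices $i$ for which $A_i$ is incompressible. Put $c_0=0$ and $c_{j+1}=2c_j+160$, so that $c_1=160$, $c_2=480$ and $c_3=1120$. A collar of $T$ is a configuration with $c=0$. Let $j\leq2$ be the largest number for which there is a configuration $B$ of order at least $j$ with $c(B)\leq c_j$, and fix such a $B$.

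Let $H$ be any configuration extending $B$ with $c(H)\leq c_{j+1}$. A surface which is incompressible in $Z_B$ is also incompressible in $Z_H$. By the choice of $j$, the order of $H$ is at most $j$. So a surface which is compressible in $Z_B$ is compressible to both sides in $Z_H$. Thus, if $H$ is reduced, Lemma \ref{reset} applies to it.

Among the configurations extending $B$ with $c\leq2c_j+52$, choose one for which $x_2$ takes its least value $x^*$. Reduce it, attach the strip given by Lemma \ref{count}(1), apply Lemma \ref{attach} and fill. Do this $100$ times, and then reduce once more. We obtain a reduced configuration $H$ extending $B$, with
\[
c(H)\leq2c_j+152\leq c_{j+1},\qquad 0<x_2(H)\leq\left(\tfrac{24}{25}\right)^{100}x^*<\frac{x^*}{24}.
\]
Lemma \ref{reset} gives a configuration $V$ extending $B$ with $c(V)\leq2c_j+52$ and $x_2(V)<x^*$. This contradicts the choice of $x^*$.
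\end{proof}

\begin{corollary}\label{tunnel}
If $K$ is a small knot, $r\neq\infty$, and $K(r)$ has Heegaard genus $g$, then $t(K)<20g+10^5$. \qed
\end{corollary}

\begin{corollary}\label{exceptional}
Let $K$ be a knot whose exterior has no closed essential surface of genus at most $100040$, for instance a small knot. Suppose that $K(r)$ is not hyperbolic, where $r\neq\infty$. Then $E(K)$ and $K(r)$ have Heegaard genus at most $100040$. If $K(r)$ is irreducible, there are universal bounds for the number of disjoint non-parallel incompressible tori in it, for the number of its JSJ pieces, and for the number of exceptional fibers in its Seifert pieces.
\end{corollary}

\begin{proof}
By geometrization, $K(r)$ is reducible, or toroidal, or a Seifert fibered space of Heegaard genus at most two. Apply Theorem \ref{main} with $g\leq2$. A Heegaard surface of $E(K)$ is also one of $K(r)$. The Heegaard genus of a closed irreducible manifold bounds the number of disjoint non-parallel incompressible tori \cite{ES}, and the numbers of JSJ pieces and of exceptional fibers \cite{SS}.
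\end{proof}

For band moves we get a substitute for the theorem of Scharlemann and Thompson.

\begin{corollary}\label{band}
Let $L$ be a satellite knot which is unknotted by a band $b$, and let $\widetilde X$ be the double cover of $S^3-\operatorname{int}N(b)$ branched along $L$. If the double branched cover of $L$ has Heegaard genus greater than $100020$, then $\widetilde X$ contains a closed essential surface of genus at most $100020$.
\end{corollary}

\begin{proof}
By the Montesinos trick, $\widetilde X$ is the exterior of a knot in $S^3$, and the double branched cover of $L$ is an integral surgery on it. If the preimage of the satellite torus is compressible, the equivariant loop theorem shows that $L$ is composite. So this cover is toroidal or reducible, and Theorem \ref{main} applies with $g\leq1$.
\end{proof}

\section{Concluding remarks}\label{sec5}

We have made no effort to lower the constants. For a lens space surgery, the Berge conjecture predicts that the tunnel number is one.

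The closed surface in $K(r)$ was used only to produce $P_2$. So the conclusion of Theorem \ref{main} holds whenever $E(K)$ contains an essential surface of genus $g$ with non-meridional boundary, whatever its number of boundary components. In particular, every such surface in the exterior of a small knot has genus greater than $(t(K)-10^5)/20$.

Our argument stops as soon as it finds one closed essential surface of low genus, and says nothing about what lies beyond it. A next step towards the two problems of the introduction would be to answer the following.

If $K(r)$ has Heegaard genus $g$, $r\neq\infty$, does $E(K)$ have a generalized Heegaard splitting in which the genus of every surface is bounded in terms of $g$? Can the number of these surfaces be bounded too?

\end{document}
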